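\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ii}{\sqrt{-1}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\title{Linear degree bounds for Hilbert's 17th problem on surfaces
and antipodal $\PP^1$-bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we show that for every nonnegative ternary form $f$ of degree
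$d$ there is a nonzero sum of squares $h$ of degree $15d$ such that $fh$ is a
sum of squares. The earlier bounds, beginning with that of Hilbert in 1893,
are quadratic in $d$, and linear growth is best possible. We also prove the
bound $31d+O(1)$ on every real projective surface with Zariski dense real
points.
\end{abstract}

\section{Introduction}

A real form which takes only nonnegative values need not be a sum of squares
of forms. By Artin's solution \cite{artin} of Hilbert's 17th problem, however,
such a form $f$ always has a \emph{multiplier}, that is, a nonzero sum of
squares $h$ such that $fh$ is a sum of squares. Once its degree is fixed, a
multiplier can be sought by semidefinite programming. So it is important to
know how large this degree must be.

For an even integer $d\geq2$, let $\mu(d)$ be the least integer such that every
nonnegative ternary form of degree $d$ has a multiplier of degree at most
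$\mu(d)$. Hilbert's theorem on ternary forms \cite{hilbert} gives
$\mu(d)\leq d^2/8$. In this paper, we determine the order of growth of
$\mu(d)$. More precisely, we prove the following (see Corollaries
\ref{cor:plane}, \ref{cor:four} and \ref{cor:surface}).

\begin{thm}\label{thm:intro}
Let $d\geq2$ be an even integer.
\begin{enumerate}
\item\label{item:plane}
$2\lfloor d/6\rfloor\leq\mu(d)\leq15d$.
\item\label{item:four}
Every nonnegative polynomial of degree $d$ in $\RR[x,y]$ is a sum of four
squares of rational functions whose numerators and denominators have degree at
most $Cd$, where $C$ is an absolute constant.
\item\label{item:surface}
Let $X\subset\PP^N$ be an integral real projective surface with Zariski dense
real points. Then every form of degree $d$ which is nonnegative on $X(\RR)$
has, in the homogeneous coordinate ring of $X$, a multiplier of degree at most
$31d+c_X$, where $c_X$ depends only on $X\subset\PP^N$.
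\end{enumerate}
\end{thm}

The closest earlier work is that of Blekherman, Sinn, Smith and Velasco
\cite{bssv}. They obtained the first improvement of Hilbert's bound, and they
proved bounds on smooth surfaces whose canonical class has negative degree.
These bounds are still quadratic in $d$. For arbitrary surfaces, one has the
tower of exponentials which follows from the general theorem of Lombardi,
Perrucci and Roy \cite{lpr}. For curves, sharp bounds are proved in
\cite{bsv}, where lower bounds on surfaces of minimal degree are also given.
We claim no novelty for the linear lower bound in \ref{item:plane}, and include
a short proof for completeness. Note that we do not determine the best
constant, and that the earlier upper bounds are better for small $d$.

Hilbert's method lowers the degree of the form a little at a time. We
instead construct a single example, and show that the property which it owes to
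the absence of real zeros is open. This resembles the way in which Miyazaki,
Sumi and Sakata \cite{mss} found plural typical ranks of tensors from a
Hurwitz--Radon family. Such an argument by itself gives a Euclidean neighborhood
of the example. In
order to reach all nonnegative forms, we introduce antipodal $\PP^1$-bundles on
the surface $w^2+f=0$. They are complex objects, and the real structure enters
only through a topological condition. Therefore one unobstructed example
spreads to a \emph{Zariski} open set of positive forms.

Several ingredients are borrowed. The deformation of an unobstructed
projective bundle from a special fiber is de Jong's method for the period-index
problem \cite{dejong}. The surface $w^2+f=0$ and its variation with $f$ were
used to study sums of squares by Colliot-Th\'el\`ene \cite{ct} and Benoist
\cite{ben1}; see also \cite{ben2}. Lemma \ref{lem:W} is an explicit form of the
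corestriction of a quaternion algebra with its orthogonal involution
\cite[\S15.B]{kmrt}. The reduction to four squares is Pfister's argument
\cite{pfister}.

\section{Preliminaries}

In this section, we fix notation and collect the known results which we use.

\begin{notation}\label{not}
\begin{enumerate}
\item
Unless otherwise stated, $X$ is a smooth geometrically irreducible projective
surface over $\RR$ with $X(\RR)\neq\emptyset$. Thus $X(\RR)$ is Zariski dense.
We write line bundles additively.
\item
We fix a very ample line bundle $L$ on $X$ and an integer $e\geq1$ such that
$(e-1)L-K_X$ is ample.
\item
We set $\lambda=L\cdot L$ and define $\gamma$ by
$(K_X+L)\cdot L=\gamma\lambda$. Then $\gamma<e$.
\item
A real section of $2L$ has a well-defined sign at each point of $X(\RR)$. We
call it nonnegative (resp.\ positive) if it is so at every point of $X(\RR)$.
\item
We denote by $\UU\subset H^0(X_\CC,2L)$ the Zariski open set of nonzero
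sections with smooth zero divisor, and by $\UU_+$ the set of real positive
elements of $\UU$.
\item
For $q\in\UU$, we denote by $Y_q$ the complex surface $w^2+q=0$ in the total
space of $L$, and by $\pi\colon Y_q\to X_\CC$ the projection. We set
$H=\pi^*L$.
\item
For $q\in\UU_+$, we denote by $\sigma$ the complex conjugation of $Y_q$. It has
no fixed point. If $u$ is a rational function on $Y_q$ or a section of $mH$, we
denote its conjugate $\overline{u\circ\sigma}$ by $u^\sigma$, and we call $u$
real if $u^\sigma=u$.
\end{enumerate}
\end{notation}

The surface $Y=Y_q$ is smooth, connected and projective, and $H$ is ample. We
have $K_Y=\pi^*(K_X+L)$, $H\cdot H=2\lambda$, $K_Y\cdot H=2\gamma\lambda$ and
\begin{equation}\label{eq:split}
H^0(Y,mH)=H^0(X_\CC,mL)\oplus wH^0(X_\CC,(m-1)L).
\end{equation}

\begin{lemma}\label{lem:rr}
We have $\chi(\OO_Y)>-e\lambda/2$, and for $m\geq e$,
$$
h^0(mH)=\chi(mH)=\chi(\OO_Y)+(m^2-\gamma m)\lambda .
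$$
\end{lemma}

\begin{proof}
If $m\geq e$, then $mH-K_Y$ is ample. So the formula follows from the Kodaira
vanishing theorem and the Riemann--Roch theorem. Let $C\in|L|$ be a smooth
curve and $g$ its genus. By Kodaira vanishing, $\chi(-L)=h^2(-L)\geq0$ and
$H^1(\OO_X)$ injects into $H^1(\OO_C)$. Therefore
$\chi(\OO_Y)=\chi(\OO_X)+\chi(-L)\geq1-g=-\gamma\lambda/2>-e\lambda/2$.
\end{proof}

\begin{lemma}\label{lem:connected}
The set $\UU_+$ is path connected. If $\UU'\subset\UU$ is a non-empty Zariski
open set, then every nonnegative section of $2L$ is a limit of elements of
$\UU'\cap\UU_+$.
\end{lemma}

\begin{proof}
The positive sections form a non-empty open convex subset of the real vector
space $H^0(X,2L)$, and its closure is the set of nonnegative sections. A proper
complex algebraic subset of $H^0(X_\CC,2L)$ meets it in a nowhere dense set.
This proves the second assertion.

The complement of $\UU$ is the cone over the dual variety of $X_\CC$ embedded
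by $2L$, and is irreducible. If it is a hypersurface, then its general element
has exactly one singular point, by the biduality theorem
\cite[Chapter 1]{gkz}. So in any case the sections with at least two singular
points lie in an algebraic set of codimension at least $2$. If a positive
section is singular at a point, then this point is not real, and the section is
also singular at the conjugate point. Hence $\UU_+$ is obtained from an open
convex set by removing a relatively closed semi-algebraic set of real
codimension at least $2$, and it is path connected.
\end{proof}

\begin{definition}
Let $P$ be a holomorphic $\PP^1$-bundle on $Y$. On a sufficiently fine open
cover, its transition functions lift to holomorphic maps $g_{ij}=g_{ji}^{-1}$
with values in $\mathrm{SL}_2(\CC)$. We denote by $w_2(P)\in H^2(Y,\ZZ/2)$ the
class of the cocycle $g_{ij}g_{jk}g_{ki}\in\{\pm1\}$. We denote by $\ad P$ the
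vector bundle of rank $3$ obtained by letting the $g_{ij}$ act on the trace
zero matrices by conjugation, and we set $\Delta(P)=c_2(\ad P)\in\ZZ$.
\end{definition}

The bundle $\ad P$ is self-dual. If $P$ is the projectivization of a vector
bundle $E$ of rank $2$, then $\ad P$ is the bundle of trace zero endomorphisms
of $E$, $w_2(P)=c_1(E)\bmod2$ and $\Delta(P)=4c_2(E)-c_1(E)^2$.

Semistability always means slope semistability, and on $Y_q$ it is taken with
respect to $H$. We recall the following facts.

\begin{thm}[{\cite[Theorem 3.1.4, Lemma 3.2.2]{hl}, \cite{maruyama}}]
\label{thm:ss}
The following hold for vector bundles on polarized smooth complex projective
varieties.
\begin{enumerate}
\item
A tensor product of semistable bundles is semistable.
\item
The pull-back of a semistable bundle by a finite surjective morphism is
semistable with respect to the pull-back of the polarization.
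\item
In an algebraic family of such varieties and bundles, semistability is a
Zariski open condition on the base.
\end{enumerate}
\end{thm}

\begin{lemma}[cf.\ \cite{dejong}]\label{lem:deform}
Let $\mathcal Y\to\UU$ be the family of the surfaces $Y_q$. Let $P_0$ be a
$\PP^1$-bundle on $Y_{q_0}$ with $H^2(\ad P_0)=0$. Then there are a connected
affine \'etale neighborhood $(T,t_0)\to(\UU,q_0)$ and a $\PP^1$-bundle on
$\mathcal Y\times_\UU T$, locally trivial in the \'etale topology, whose
restriction to the fiber over $t_0$ is $P_0$.
\end{lemma}

\begin{proof}
By GAGA, $P_0$ corresponds to an Azumaya algebra of rank $4$. The obstruction
to extending such an algebra over a small extension of Artinian base rings with
kernel $I$ lies in $H^2(\ad P_0)\otimes I=0$. So it extends over the formal
neighborhood of $q_0$. By Grothendieck's existence theorem it extends over the
completed local ring of $\UU$ at $q_0$, and by Artin's approximation theorem
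\cite{martin} it extends over an \'etale neighborhood.
\end{proof}

\section{Antipodal $\PP^1$-bundles}

Let $\omega$ be the nonzero element of $H^2(S^2,\ZZ/2)$.

\begin{definition}
Let $q\in\UU_+$. A continuous map $\psi\colon Y_q\to S^2$ is called
\emph{antipodal} if $\psi\circ\sigma=-\psi$. A holomorphic $\PP^1$-bundle $P$
on $Y_q$ is called \emph{antipodal} if $w_2(P)=\psi^*\omega$ for some antipodal
map $\psi$.
\end{definition}

Note that $P$ is not required to be defined over $\RR$. First we show that $P$
and its conjugate together give a vector bundle with a quaternionic structure.

\begin{lemma}\label{lem:W}
Let $q\in\UU_+$, and let $P$ be an antipodal $\PP^1$-bundle on $Y=Y_q$ such
that $\ad P$ is semistable. Then there is a holomorphic vector bundle $W$ of
rank $4$ on $Y$, with a nondegenerate symmetric bilinear form
$\langle\ ,\ \rangle\colon W\times W\to\OO_Y$, an isomorphism
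$\vol\colon\bigwedge^4W\to\OO_Y$ and an antiholomorphic, fiberwise antilinear
map $J\colon W\to W$ covering $\sigma$, which has the following properties.
\begin{enumerate}
\item\label{item:J}
$J^2=-1$, and for sections of $W$ or of its twists $W(mH)$,
$$
\langle Js,Jt\rangle=\langle s,t\rangle^\sigma,\qquad
\vol(Js_1,\ldots,Js_4)=-\vol(s_1,\ldots,s_4)^\sigma .
$$
\item\label{item:gram}
$\det(\langle s_i,s_j\rangle)_{1\leq i,j\leq4}=\vol(s_1,\ldots,s_4)^2$.
\item\label{item:iso}
If $s\in H^0(W(mH))$ and $s$, $Js$ are linearly independent over $\CC(Y)$, then
their span is not totally isotropic.
\item\label{item:sub}
$N\cdot H\leq0$ for every invertible subsheaf $N$ of $W$.
\item\label{item:h0}
$h^0(W(mH))\geq4\chi(mH)-\Delta(P)$ for $m\geq e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $S^2$ by the six open hemispheres $\{\pm x_a>0\}$, indexed by
$\pm1,\pm2,\pm3$. This is a good cover whose nerve is the octahedron. Define
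cochains with values in $\{\pm1\}$ by
\begin{align*}
\eta_a=-1&\iff a>0,\\
\varepsilon_{ab}=-1&\iff\{a,b\}\text{ is one of }\{1,-2\},\{1,-3\},\{2,-3\},\\
\theta_{abc}=-1&\iff\{a,b,c\}=\{1,-2,3\}.
\end{align*}
Then $\theta$ represents $\omega$. By inspecting the vertices, edges and faces
of the octahedron, we see that
\begin{equation}\label{eq:signs}
\eta_a\eta_{-a}=-1,\qquad
\varepsilon_{ab}\varepsilon_{-a,-b}=\eta_a\eta_b,\qquad
\varepsilon_{ab}\varepsilon_{bc}\varepsilon_{ca}=\theta_{abc}\theta_{-a,-b,-c}.
\end{equation}

Let $\psi$ be an antipodal map with $w_2(P)=\psi^*\omega$. Since $\sigma$ has
no fixed point, there are arbitrarily fine open covers $\{V_i\}$ of $Y$ with an
involution $i\mapsto i'$ of the index set and a map $i\mapsto a(i)$ such that
$V_{i'}=\sigma(V_i)$, $a(i')=-a(i)$ and $\psi(V_i)$ lies in the hemisphere
$a(i)$. We pull back $\eta$, $\varepsilon$ and $\theta$ by $i\mapsto a(i)$. If
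the cover is fine enough, then after changing the signs of the lifts $g_{ij}$
we may assume that $g_{ij}g_{jk}g_{ki}=\theta_{ijk}$.

For a holomorphic matrix-valued function $u$ on an open set $V$, set
$u^*=\overline{(u\circ\sigma)}^{\,\top}$, which is holomorphic on $\sigma(V)$.
Let $W$ be the bundle whose sections are the families of holomorphic
$2\times2$ matrices $s_i$ on $V_i$ with
\begin{equation}\label{eq:glue}
s_i=\varepsilon_{ij}\,g_{ij}\,s_j\,g_{i'j'}^*.
\end{equation}
The cocycle condition is the third identity of (\ref{eq:signs}). Set
$(Js)_i=\eta_is_{i'}^*$. By applying $*$ to (\ref{eq:glue}) for the pair
$(i',j')$, we obtain $s_{i'}^*=\varepsilon_{i'j'}g_{ij}s_{j'}^*g_{i'j'}^*$. So
$Js$ satisfies (\ref{eq:glue}) by the second identity of (\ref{eq:signs}), and
$J^2=-1$ by the first. Since $H$ is defined over $\RR$, $J$ also acts on
$W(mH)$.

Set $\langle s,t\rangle=\det(s+t)-\det s-\det t$, and let $\vol$ be the
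determinant with respect to the basis of matrix units. Both are preserved by
the transformations (\ref{eq:glue}). Transposition preserves
$\langle\ ,\ \rangle$ and changes the sign of $\vol$, which gives \ref{item:J}.
The Gram matrix of the matrix units has determinant $1$, which gives
\ref{item:gram}.

A totally isotropic plane of $2\times2$ matrices consists either of the
matrices with image in a given line or of the matrices vanishing on a given
line. These two types form two disjoint closed families. The transformations
(\ref{eq:glue}) preserve the type, and $J$ reverses it. Suppose that
\ref{item:iso} fails. The set of points where $s$ and $Js$ are independent is
non-empty, Zariski open and $\sigma$-stable. It is connected, so the type of
their span is constant on it. But $J$ carries the span at $y$ to the span at
$\sigma(y)$. This is a contradiction.

Let $(\ad P)^\sigma$ be the conjugate of the bundle $\ad P$. It is semistable,
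and its second Chern number is $\Delta(P)$. The tensor square of the standard
representation of $\mathrm{SL}_2$ is the sum of the trivial and the adjoint
representations. So (\ref{eq:glue}) gives
\begin{equation}\label{eq:WW}
W\otimes W\cong(\OO_Y\oplus\ad P)\otimes(\OO_Y\oplus(\ad P)^\sigma).
\end{equation}
By Theorem \ref{thm:ss}, this bundle is semistable of degree $0$. If
$N\subset W$, then $N\otimes N\subset W\otimes W$, and \ref{item:sub} follows.

Since $c_1(W)=0$, (\ref{eq:WW}) also gives $8\,\mathrm{ch}_2(W)=-8\Delta(P)$.
Hence $\chi(W(mH))=4\chi(mH)-\Delta(P)$. By Serre duality, $H^2(W(mH))$ is dual
to $\mathrm{Hom}(\OO_Y(mH-K_Y),W)$. For $m\geq e$ this is zero by
\ref{item:sub}, since $(mH-K_Y)\cdot H=2(m-\gamma)\lambda>0$. This proves
\ref{item:h0}.
\end{proof}

Next we prove the openness theorem on which the argument rests.

\begin{thm}\label{thm:open}
Let $q_0\in\UU_+$, and let $P_0$ be an antipodal $\PP^1$-bundle on $Y_{q_0}$
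such that $\ad P_0$ is semistable and $H^2(\ad P_0)=0$. Then there is a
non-empty Zariski open set $\UU'\subset\UU$ such that, for every
$q\in\UU'\cap\UU_+$, the surface $Y_q$ carries an antipodal $\PP^1$-bundle $P$
with $\ad P$ semistable and $\Delta(P)=\Delta(P_0)$.
\end{thm}

\begin{proof}
Take $T$ as in Lemma \ref{lem:deform}. For $t\in T$, let $q(t)$ be its image in
$\UU$ and $P_t$ the bundle on $Y_{q(t)}$. The variety $T$ is smooth and
connected, hence irreducible. By Theorem \ref{thm:ss}, after replacing $T$ by a
Zariski neighborhood of $t_0$, we may assume that every $\ad P_t$ is
semistable. We have $\Delta(P_t)=\Delta(P_0)$ for all $t$.

The pairs $(q,b)$ with $q\in\UU$ and $b\in H^2(Y_q,\ZZ/2)$ form a finite
covering space of $\UU$. Let $\mathcal C$ be its connected component containing
$(q_0,w_2(P_0))$. The map $t\mapsto(q(t),w_2(P_t))$ is continuous, so it sends
$T$ into $\mathcal C$.

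Choose a non-empty Zariski open set $\UU'\subset\UU$ over which $T\to\UU$ is
finite and surjective. Let $T'\subset T$ and $\mathcal C'\subset\mathcal C$ be
the preimages of $\UU'$. Then $\mathcal C'$ is connected, because it is the
complement of a proper analytic subset in a connected complex manifold. The map
$T'\to\mathcal C'$ is a map of non-empty covering spaces of $\UU'$ with
connected target. Therefore it is surjective.

Now let $q\in\UU'\cap\UU_+$. By Lemma \ref{lem:connected}, there is a smooth
path from $q_0$ to $q$ in $\UU_+$. The surfaces over this path form a proper
smooth family over $[0,1]$, and $\sigma$ acts on it fiberwise. By integrating a
$\sigma$-invariant lift of the unit vector field of $[0,1]$, we obtain a
$\sigma$-equivariant trivialization of this family. Let $\psi_0$ be an
antipodal map with $w_2(P_0)=\psi_0^*\omega$. The trivialization carries
$\psi_0$ to an antipodal map $\psi\colon Y_q\to S^2$, and $(q,\psi^*\omega)$
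lies in $\mathcal C'$. So there is $t\in T'$ with $q(t)=q$ and
$w_2(P_t)=\psi^*\omega$. We take $P=P_t$.
\end{proof}

\section{Multipliers of nonnegative sections}

In this section, we show that a single bundle with the following properties
gives a degree bound for all nonnegative sections of $2L$.

\begin{definition}\label{cond}
Let $q_0\in\UU_+$. We say that a $\PP^1$-bundle $P_0$ on $Y_{q_0}$ satisfies
Condition \ref{cond} if $P_0$ is antipodal, $\ad P_0$ is semistable,
$H^2(\ad P_0)=0$ and $\Delta(P_0)\leq(8e^2-4e)\lambda$.
\end{definition}

\begin{thm}\label{thm:criterion}
Suppose that there is a $\PP^1$-bundle satisfying Condition \ref{cond}. Then
for every nonnegative $f\in H^0(X,2L)$, there are real sections
$g_1,\ldots,g_5$ of $16eL$ and real sections $h_1,\ldots,h_5$ of $(16e-1)L$
such that
$$
f\sum_{i=1}^5h_i^2=\sum_{i=1}^5g_i^2
\qquad\text{and}\qquad\sum_{i=1}^5h_i^2\neq0 .
$$
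\end{thm}

In preparation for the proof, we construct a vanishing sum of squares on the
double cover.

\begin{prop}\label{prop:relation}
Let $q\in\UU_+$. Suppose that $Y=Y_q$ carries an antipodal $\PP^1$-bundle $P$
with $\ad P$ semistable and $\Delta(P)\leq(8e^2-4e)\lambda$. Then there are
real sections $r_1,\ldots,r_5$ of $16eH$, not all zero, with
$r_1^2+\cdots+r_5^2=0$.
\end{prop}

\begin{proof}
Let $W$ be the bundle of Lemma \ref{lem:W}. By Lemma \ref{lem:W} \ref{item:h0},
Lemma \ref{lem:rr} and $\gamma<e$, we have
$$
h^0(W(2eH))\geq4\chi(\OO_Y)+(16e^2-8e\gamma)\lambda-\Delta(P)>2e\lambda>0
$$
and
$$
h^0(W(6eH))-2h^0(8eH)\geq2\chi(\OO_Y)+(16e^2-8e\gamma)\lambda-\Delta(P)
>3e\lambda>0 .
$$
By the first inequality, there is a nonzero $s\in H^0(W(2eH))$. By the second,
there is a nonzero $t\in H^0(W(6eH))$ with
$\langle s,t\rangle=\langle Js,t\rangle=0$. By Lemma \ref{lem:W} \ref{item:J},
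$Jt$ is also orthogonal to $s$ and $Js$.

\medskip
\emph{Case 1: each of the pairs $s,Js$ and $t,Jt$ is linearly independent over
$\CC(Y)$.}
Set $\alpha=\langle s,s\rangle$ and $\beta=\langle s,Js\rangle$. Then
$\beta^\sigma=\langle Js,J^2s\rangle=-\beta$. So we can write
$\alpha=a_1+\ii a_2$ and $\beta=\ii a_3$ with real sections $a_1,a_2,a_3$ of
$4eH$. The Gram determinant of $s,Js$ is
$$
\alpha\alpha^\sigma-\beta^2=a_1^2+a_2^2+a_3^2 ,
$$
and the $a_i$ are not all zero by Lemma \ref{lem:W} \ref{item:iso}. In the same
way, the Gram determinant of $t,Jt$ is $b_1^2+b_2^2+b_3^2$ with real sections
$b_i$ of $12eH$.

If $\sum a_i^2=0$, we obtain the required relation by multiplying the $a_i$ by
a nonzero real section of $12eH$. So assume that $\sum a_i^2\neq0$. Then the
span of $s,Js$ over $\CC(Y)$ is nondegenerate, and $t,Jt$ span its orthogonal
complement. Hence the section $v=\vol(s,Js,t,Jt)$ of $16eH$ is not zero. By
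Lemma \ref{lem:W} \ref{item:J},
$$
-v^\sigma=\vol(Js,-s,Jt,-t)=v .
$$
Thus $v=\ii r$ with $r$ real and nonzero. By Lemma \ref{lem:W} \ref{item:gram},
$$
-r^2=\Big(\sum_{i=1}^3a_i^2\Big)\Big(\sum_{i=1}^3b_i^2\Big)
=\Big(\sum_{i=1}^3a_ib_i\Big)^2+\sum_{i<j}(a_ib_j-a_jb_i)^2 .
$$
This is the required relation.

\medskip
\emph{Case 2: $Ju=\xi u$ for some $\xi\in\CC(Y)$, where $u$ is $s$ or $t$.}
Then $-u=J(\xi u)=\xi^\sigma\xi u$, so that $\xi\xi^\sigma=-1$. In particular,
$\xi$ is not constant. Let $m\in\{2e,6e\}$ be such that $u\in H^0(W(mH))$, and
let $N\subset W$ be the saturated subsheaf of rank one determined by $u$. It is
reflexive, hence invertible, and $u$ and $Ju$ are sections of $N(mH)$. The
polar divisor of $\xi$ is therefore bounded by the zero divisor of the section
$u$ of $N(mH)$. By Lemma \ref{lem:W} \ref{item:sub}, its intersection number
with $H$ is at most $2m\lambda\leq12e\lambda$.

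For general $z\in\CC$, the zero divisor $\Gamma$ of $\xi-z$ is reduced by
Bertini's theorem. It is linearly equivalent to the polar divisor of $\xi$, so
$\Gamma\cdot H\leq12e\lambda$. By passing to the normalizations of the
components $\Gamma_i$ of $\Gamma$, we see that
$$
h^0(\Gamma,16eH)\leq\sum_i(16e\,\Gamma_i\cdot H+1)\leq(16e+1)\cdot12e\lambda .
$$
On the other hand, Lemma \ref{lem:rr} gives
$$
h^0(Y,16eH)>(240e^2-e/2)\lambda>(16e+1)\cdot12e\lambda .
$$
So there is a nonzero section $p_0$ of $16eH$ which vanishes on $\Gamma$. Then
$p_1=p_0/(\xi-z)$ and $p_2=\xi p_1=p_0+zp_1$ are nonzero holomorphic sections
of $16eH$, and $p_1p_1^\sigma+p_2p_2^\sigma=0$. The real and imaginary parts of
$p_1$ and $p_2$ with respect to $\sigma$ give the required relation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Take $\UU'$ as in Theorem \ref{thm:open}, and let $q\in\UU'\cap\UU_+$. Let
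$r_1,\ldots,r_5$ be the sections given by Proposition \ref{prop:relation}. By
(\ref{eq:split}), we can write $r_i=g_i+wh_i$ with real sections $g_i$ of
$16eL$ and $h_i$ of $(16e-1)L$. Since $w^2=-q$, the first component of
$\sum r_i^2=0$ in the decomposition (\ref{eq:split}) is
\begin{equation}\label{eq:cert}
q\sum h_i^2=\sum g_i^2 .
\end{equation}
We scale the nonzero tuple $(g_1,\ldots,g_5,h_1,\ldots,h_5)$ so that it lies on
the unit sphere of a fixed norm.

By Lemma \ref{lem:connected}, $f$ is the limit of a sequence in
$\UU'\cap\UU_+$. By compactness, a subsequence of the corresponding tuples
converges. The limit is a nonzero tuple which satisfies (\ref{eq:cert}) with
$f$ in place of $q$. If $\sum h_i^2=0$, then also $\sum g_i^2=0$. In that case
all $g_i$ and $h_i$ vanish on the Zariski dense set $X(\RR)$, and the tuple is
zero. Therefore $\sum h_i^2\neq0$.
\end{proof}

\section{Existence of $\PP^1$-bundles with Condition \ref{cond} and linear
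degree bounds}

In this section, we construct a bundle with Condition \ref{cond} and deduce
Theorem \ref{thm:intro}. Set
$$
A_1=\begin{pmatrix}\ii&0\\0&-\ii\end{pmatrix},\quad
A_2=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
A_3=\begin{pmatrix}0&\ii\\\ii&0\end{pmatrix}
$$
and $A(z)=z_0I+z_1A_1+z_2A_2+z_3A_3$. As endomorphisms of $\CC^2=\RR^4$, the
$A_i$ are orthogonal, skew-symmetric and pairwise anticommuting, that is, they
form a Hurwitz--Radon family of order $4$. We have
$$
\det A(z)=z_0^2+z_1^2+z_2^2+z_3^2 .
$$
In the terminology of \cite{mss}, $(A_1;A_2;A_3;I)$ is an absolutely
nonsingular tensor: the quadric $Q=\{\det A(z)=0\}\subset\PP^3$ has no real
point.

We identify $Q(\CC)$ with $\PP^1\times\PP^1$ by sending $z$ to the image and
the kernel of $A(z)$. Then $\OO_Q(1)=\OO(1,1)$.

\begin{lemma}\label{lem:quadric}
The first projection $Q(\CC)\to\PP^1=S^2$ carries complex conjugation to the
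antipodal map. The reflection $z_0\mapsto-z_0$ exchanges the two factors of
$Q(\CC)$.
\end{lemma}

\begin{proof}
We have $A(\bar z)=A_2\overline{A(z)}A_2^{-1}$, and
$(v_1:v_2)\mapsto(\bar v_2:-\bar v_1)$ is the antipodal map of the Riemann
sphere. The reflection replaces $A(z)$ by the negative of its adjugate, which
exchanges the image and the kernel.
\end{proof}

\begin{prop}\label{prop:exist}
There is a $\PP^1$-bundle satisfying Condition \ref{cond}.
\end{prop}

\begin{proof}
Three general real sections $u_1,u_2,u_3$ of $L$ have no common complex zero,
and define a finite morphism $X\to\PP^2$ of degree $\lambda$. After composing
it with a general element of $\mathrm{GL}_3(\RR)$, we may assume by Kleiman's
transversality theorem \cite{kleiman} that $q_0=u_1^2+u_2^2+u_3^2$ has smooth
zero divisor. Then $q_0\in\UU_+$. Set $Y=Y_{q_0}$. The morphism
$$
\varphi=(w:u_1:u_2:u_3)\colon Y\to Q
$$
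is finite of degree $\lambda$ and commutes with complex conjugation. By Lemma
\ref{lem:quadric}, its composite $\psi$ with the first projection is antipodal.

Set $M=\varphi^*\OO(1,0)$ and $M'=\varphi^*\OO(0,1)$. These line bundles are
nef, $M+M'=H$ and $\psi^*\omega=c_1(M)\bmod2$. By Lemma \ref{lem:quadric}, the
involution $w\mapsto-w$ exchanges them. Therefore
$$
M\cdot M=M'\cdot M'=0,\qquad M\cdot M'=\lambda,\qquad
K_Y\cdot M=K_Y\cdot M'=\gamma\lambda .
$$

Two coprime binary forms of degree $e$ on the second factor of $Q$ give an
exact sequence
$$
0\to\OO(2e-1,-2e)\to\OO(2e-1,-e)^{\oplus2}\to\OO(2e-1,0)\to0 .
$$
Choose a nonzero section of $\OO(2e-1,0)$, and let
$F\subset\OO(2e-1,-e)^{\oplus2}$ be the preimage of the subsheaf which it
generates. Then $H^0(F)=0$, and we have an exact sequence
$$
0\to\OO(2e-1,-2e)\to F\to\OO\to0 .
$$
Thus $F$ is a vector bundle of rank $2$ and of degree $-1$ with respect to
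$\OO(1,1)$. An invertible subsheaf of $F$ of nonnegative degree cannot lie in
$\OO(2e-1,-2e)$. So it would map isomorphically to $\OO$, which contradicts
$H^0(F)=0$. Hence $F$ is stable.

Set $E=\varphi^*F$ and $D=(2e-1)M-2eM'$, and let $P_0$ be the projectivization
of $E$. We have an exact sequence $0\to\OO_Y(D)\to E\to\OO_Y\to0$. So
$$
w_2(P_0)=c_1(M)\bmod2=\psi^*\omega,\qquad
\Delta(P_0)=-D\cdot D=(8e^2-4e)\lambda .
$$
By Theorem \ref{thm:ss}, $E\otimes E^\vee=\OO_Y\oplus\ad P_0$ is semistable,
and so is $\ad P_0$.

It remains to show that $H^2(\ad P_0)=0$, or equivalently that
$H^0(\ad P_0\otimes K_Y)=0$. The kernel of the natural surjection
$\ad P_0\to\mathcal{H}om(\OO_Y(D),\OO_Y)$ consists of the trace zero
endomorphisms which preserve $\OO_Y(D)$. By subtracting scalars, we identify it
with the sheaf of endomorphisms which vanish on $\OO_Y(D)$, that is, with $E$.
So we have an exact sequence
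$$
0\to E\to\ad P_0\to\OO_Y(-D)\to0 .
$$
Moreover $E\subset\OO_Y((2e-1)M-eM')^{\oplus2}$. Now
\begin{align*}
(K_Y+(2e-1)M-eM')\cdot M&=(\gamma-e)\lambda<0,\\
(K_Y-D)\cdot M'&=(\gamma-2e+1)\lambda<0 .
\end{align*}
Since $M$ and $M'$ are nef, we see that $H^0(E\otimes K_Y)=0$ and
$H^0(K_Y-D)=0$. This completes the proof.
\end{proof}

By Theorem \ref{thm:criterion} and Proposition \ref{prop:exist}, we obtain the
main result.

\begin{thm}\label{thm:main}
Let $X$ be a smooth geometrically irreducible real projective surface with a
real point. Let $L$ be a very ample line bundle on $X$, and let $e\geq1$ be an
integer such that $(e-1)L-K_X$ is ample. Then for every nonnegative
$f\in H^0(X,2L)$, there is a nonzero sum $h$ of five squares of sections of
$(16e-1)L$ such that $fh$ is a sum of five squares of sections of $16eL$.
\end{thm}

\begin{cor}\label{cor:plane}
For every even $d\geq2$, we have $2\lfloor d/6\rfloor\leq\mu(d)\leq15d$.
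\end{cor}

\begin{proof}
The upper bound is the case $X=\PP^2$, $L=\OO(d/2)$, $e=1$ of Theorem
\ref{thm:main}.

For the lower bound, we may assume that $m=\lfloor d/6\rfloor\geq1$. Robinson's
polynomial \cite{robinson}
$$
R=x^6+y^6+1-(x^4y^2+x^2y^4+x^4+y^4+x^2+y^2)+3x^2y^2
$$
is nonnegative by Schur's inequality. It takes the value $1$ at the origin and
vanishes at the other eight points of $\{-1,0,1\}^2$. Let $\tau$ be twice the
Chebyshev polynomial of degree $m$. Then $S=\tau^{-1}(\{-1,0,1\})$ consists of
$3m$ real numbers, and $S_0=\tau^{-1}(0)$ consists of $m$ of them. The
polynomial $f=R(\tau(x),\tau(y))$ is nonnegative of degree $6m\leq d$. It
vanishes on $S^2\setminus S_0^2$ and equals $1$ on $S_0^2$.

Suppose that $f\sum h_i^2=\sum g_i^2$ with $\deg h_i<m$. Then $\deg g_i<4m$,
and $g_i$ vanishes on $S^2\setminus S_0^2$. Let $\rho_i$ be the remainder of
$g_i$ modulo $\tau(x)^3-\tau(x)$ and $\tau(y)^3-\tau(y)$. It agrees with $g_i$
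on $S^2$, its total degree is less than $4m$, and its degree in each variable
is less than $3m$. For $x_0\in S\setminus S_0$, the polynomial $\rho_i(x_0,y)$
has $3m$ roots, so it is zero. Hence $\tau(x)^2-1$ divides $\rho_i$, and
similarly $\tau(y)^2-1$ divides $\rho_i$. Their product has degree $4m$, so
$\rho_i=0$. Thus every $g_i$ vanishes on $S_0^2$, and so does every $h_i$.
Since $\deg h_i<m$, we see that $h_i=0$. Therefore the homogenization of $f$ in
degree $d$ has no multiplier of degree less than $2m$.
\end{proof}

We define the \emph{size} of a rational function to be the maximum of the
degrees of its numerator and denominator.

\begin{cor}\label{cor:four}
There is an absolute constant $C$ such that every nonnegative polynomial of
degree $d$ in $\RR[x,y]$ is a sum of four squares of rational functions of size
at most $Cd$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, such a polynomial is a sum of $25$ squares of
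rational functions of size $O(d)$. So it suffices to show that if
$u_0,\ldots,u_4\in\RR(x,y)$ are nonzero and of size at most $\delta$, where
$\delta\geq1$, then $f=\sum u_i^2$ is a sum of four squares of functions of
size $O(\delta)$. We follow \cite{pfister}. Apart from one dimension count, the
argument uses a bounded number of field operations, so all sizes remain
$O(\delta)$.

Set $b=u_2^2+u_3^2+u_4^2$ and $c=u_2^2+u_3^2$. These are the norms of the
orthogonal pure quaternions $p=(u_2,u_3,u_4)$ and $p'=(u_3,-u_2,0)$. Set
$n(t_1,t_2)=t_1^2+ct_2^2$. Then $n(t_1,t_2)+b\,n(t_3,t_4)$ is the norm of
$t_1+t_2p'+t_3p+t_4p'p$, and hence a sum of four squares. Consider
$$
\Phi(t)=n(t_1,t_2)-fb\,n(t_3,t_4),\qquad\zeta=u_0+\ii u_1 .
$$
The form $\Phi$ is the norm form of a quaternion algebra, so it is
multiplicative.

We look for a solution of $\Phi(t)=\zeta t_5^2$ in complex polynomials of
degree at most $k$. After clearing denominators, this is a system of at most
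$\binom{2k+O(\delta)}2$ homogeneous equations in $5\binom{k+2}2$ unknowns. So
it has a nonzero solution for some $k=O(\delta)$. If $t_5=0$, then $\Phi$ is
isotropic over $\CC(x,y)$, and the isotropic vector gives a representation of
any element. So in either case we obtain $v,v'\in\RR(x,y)^4$, not both zero,
with $\Phi(v+\zeta v')=\zeta$.

Since $\zeta^2=2u_0\zeta-(f-b)$, comparing the coefficients of $1$ in the basis
$1,\zeta$ gives $\Phi(v)=(f-b)\Phi(v')$. Therefore $\Phi$ represents $f-b$ over
$\RR(x,y)$: by multiplicativity if $\Phi(v')\neq0$, and by isotropy otherwise.
Thus $n_1-fbn_2=f-b$ for two values $n_1,n_2$ of $n$, that is,
$$
f=\frac{n_1+b}{1+bn_2}.
$$
The numerator and the denominator are sums of four squares. So is $f$, by
Euler's four-square identity.
\end{proof}

\begin{cor}\label{cor:surface}
Let $X\subset\PP^N$ be an integral real projective surface, possibly singular,
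with Zariski dense real points, and let $R$ be its homogeneous coordinate ring.
Then there is a constant $c_X$ such that, for every even $d$, every $f\in R_d$
which is nonnegative on $X(\RR)$ has a multiplier in $R$ of degree at most
$31d+c_X$.
\end{cor}

\begin{proof}
Let $X'\to X$ be a resolution of singularities over $\RR$. Then $X'$ has a real
point and is geometrically irreducible. The pull-back $B$ of $\OO(1)$ is
globally generated and big. Fix a very ample line bundle $L_0$ on $X'$ such
that $L_0-K_{X'}$ is ample. Fix nonzero real sections $s$ of $L_0$ and $t$ of
$kB-32L_0$, for some sufficiently large $k$. The ring
$R'=\bigoplus_{m\geq0}H^0(X',mB)$ is finite over $R$ and has the same field of
fractions. So we can also fix a nonzero homogeneous $r\in R$ with
$rR'\subset R$.

The line bundle $L=(d/2)B+L_0$ is very ample, and $L-K_{X'}$ is ample. By
Theorem \ref{thm:main} with $e=2$, applied to $fs^2$, we have
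$fs^2\sum h_i^2=\sum g_i^2$, where the $h_i\in H^0(X',31L)$ are not all zero
and $g_i\in H^0(X',32L)$. Then
$$
f\sum(rsth_i)^2=\sum(rtg_i)^2
$$
is an identity in which all the squared elements lie in $R$. The multiplier has
degree $31d+2k+2\deg r$.
\end{proof}

\end{document}
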